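# Testing the Cointegration Rank with Exact Level and No Loss of Local Power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the hypothesis that the cointegration rank of a vector autoregression is at most $r$. Johansen (1995) argued that the critical values of his trace test remain valid when the true rank is below $r$. We disprove this: the limiting rejection probability tends to one with the number of common trends. The sequential testing procedure also has worst-case error tending to one. We then construct a test that has the stated level at every sample size, for all coefficient values and all i.i.d. error distributions. In the standard I(1) model of rank $r$, and under local alternatives, it takes the same decision as the trace test with probability approaching one. Among non-explosive Gaussian systems, it detects every alternative that any test can detect, up to a logarithmic factor in the separation.

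## 1 Introduction

This paper asks whether the cointegration rank of a vector autoregression (VAR) can be tested at a guaranteed level without giving up the power of the trace test of Johansen (1991). The null hypothesis is that the long-run coefficient matrix has rank at most $r$. The tabulated critical values are derived at fixed parameters for which the rank equals $r$ and the process is I(1). But the hypothesis also contains systems of smaller rank, systems with slow error correction, and systems close to I(2).

The resulting dependence on nuisance parameters has been studied extensively. Nielsen (2004) traces the finite-sample distortions of the trace test to its lack of similarity. Johansen (2002) derives a Bartlett correction, and Cavaliere, Rahbek, and Taylor (2012) justify a bootstrap procedure. Hallin, van den Akker, and Werker (2016) construct asymptotically distribution-free tests. The guarantees for these procedures are asymptotic and require the I(1) conditions.

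For ranks below $r$, Johansen (1995, pp. 157–158, 168) argues from simulations that the limit distributions are stochastically smaller than the tabulated one. Bernstein and Nielsen (2019) tabulate such rank-deficient limits.

The closest work to ours is Chen and Fang (2019). They refute the analogue of Johansen's conjecture for the Kleibergen–Paap statistic, using a Gaussian matrix whose covariance is not a Kronecker product. That example does not involve the trace statistic or its Brownian limit. They also give bootstrap tests of rank at most $r$, with cointegration as one application. Those tests control size asymptotically, at fixed parameters and along certain local perturbations.

Our first result is that the conjecture fails for the trace statistic itself. With $m$ common trends, the smallest eigenvalue of Johansen's limit matrix is at least a constant times $m$, with probability exponentially close to one. Onatski and Wang (2018) found that the limiting spectral distribution of such a matrix, divided by $m$, is supported away from zero. That points to our conclusion, but does not control any fixed number of smallest eigenvalues. Onatski and Wang (2019) treat the extreme eigenvalues when the dimension is proportional to the sample size.

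Our main result is a test with three properties.

1. Its rejection probability under the null is at most $\alpha$ at every sample size. No condition on the roots or on the moments of the errors is needed.
2. It is asymptotically equivalent to the trace test in the standard model and under local alternatives.
3. It is consistent against all non-explosive Gaussian alternatives whose Bhattacharyya distance from the null grows faster than $(\log T)^4$. No test can separate the hypotheses if this distance stays bounded.

To our knowledge, no earlier test has both of the first two properties.

The construction uses the fact that, under the null, some linear filter of the data is exactly a random walk. We compute a random walk statistic for every filter and reject if all filters are rejected. Validity then follows by projection, as in Anderson and Rubin (1949). The difficulty is to show that minimizing over filters costs no power. We achieve this by sampling at a low frequency, an idea related to Bierens (1997) and Müller and Watson (2013), and by penalizing the variance ratio of Lo and MacKinlay (1988).

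Maximizing a $p$-value over nuisance parameters is also the principle of Berger and Boos (1994) and Dufour (2006). Our first result shows that maximizing the $p$-value of the trace statistic over the whole null hypothesis loses essentially all local power in large systems.

We assume that an upper bound on the lag order is known, and we use the specification with an unrestricted constant and a restricted trend. The distribution-free test requires a global optimization. We also give a closed-form version, which has the stated level under Gaussian errors and is uniformly asymptotically valid under martingale difference errors.

Section 2 presents the model and the size results for the trace test. Section 3 defines the new test, Section 4 gives its asymptotic theory, and Section 5 treats non-local alternatives. Section 6 concludes. Proofs are in the appendix.

We write $|v|$ for the Euclidean norm, $\|A\|$ and $\|A\|_F$ for the spectral and Frobenius norms, and $\lambda_{\min}$ for the smallest eigenvalue. $P_A$ is the projector on the column space of $A$, and $M_A=I-P_A$. The relation $\succeq$ is the positive semidefinite order. Integrals without limits run over $[0,1]$, and $W_m$ is an $m$-dimensional standard Brownian motion. Weak convergence is denoted by $\Rightarrow$, and "wpa1" means with probability approaching one.

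## 2 Model and Size of the Trace Test

The $p$-dimensional series $X_t$ satisfies

$$
\Delta X_t=\Pi X_{t-1}+\pi t+\sum_{j=1}^{\ell-1}\Gamma_j\Delta X_{t-j}+\mu+e_t,\qquad t=1,\dots,T, \tag{1}
$$

with observed non-random initial values $X_{1-\ell},\dots,X_0$. The hypothesis is

$$
H(r):\quad \operatorname{rank}(\Pi,\pi)\le r .
$$

Throughout, $k=p-r\ge1$, and the level $\alpha\in(0,1)$ is fixed.

Let $Z_t=(1,\Delta X_{t-1}',\dots,\Delta X_{t-\ell+1}')'$. Let $\hat\lambda_1\ge\dots\ge\hat\lambda_p$ be the squared sample canonical correlations between $\Delta X_t$ and $(X_{t-1}',t)'$, after partialling out $Z_t$. The trace statistic is

$$
LR_r=-T\sum_{j>r}\log(1-\hat\lambda_j).
$$

We call a parameter value *regular of rank $r_0$* if $\operatorname{rank}\Pi=\operatorname{rank}(\Pi,\pi)=r_0$, the characteristic polynomial of (1) has exactly $p-r_0$ roots at one, and its other roots lie outside the unit circle. These are the usual I(1) conditions.

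For a continuous semimartingale $J$, define

$$
\mathcal Q(J)=\int dJ\,F'\Big(\int FF'\Big)^{-1}\int F\,dJ',\qquad F(s)=\begin{pmatrix}J(s)-\int J\\ s-1/2\end{pmatrix}.
$$

Random constants, such as $\int J$, are taken outside the Itô integrals.

Suppose the parameter is regular of rank $r_0$ and the errors are i.i.d. Gaussian. Then $T(\hat\lambda_{r_0+1},\dots,\hat\lambda_p)$ converges in distribution to the eigenvalues of $\mathcal Q(W_{p-r_0})$ (Johansen, 1995, Chapter 11). Let $\Psi_k$ be the distribution function of $\operatorname{Tr}\mathcal Q(W_k)$, and let $c_k$ be its $1-\alpha$ quantile. The trace test rejects $H(r)$ if $LR_r>c_k$.

**Theorem 2.1 (Size of the Trace Test).**

*(i) There are absolute constants $c,C>0$ such that, for every $m$,*

$$
\mathbb P\{\lambda_{\min}(\mathcal Q(W_m))\ge cm\}\ge1-Ce^{-cm}.
$$

*Hence, in a regular Gaussian model of rank $r_0\le r$,*

$$
\liminf_{T\to\infty}\mathbb P(LR_r>x)\ge1-Ce^{-c(p-r_0)}\qquad\text{for all }x<ck(p-r_0).
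$$

*(ii) Fix $k\ge1$, and let $\ell=1$ and $p=r+k$. Then*

$$
\lim_{r\to\infty}\ \liminf_{T\to\infty}\ \sup\ \mathbb P\{LR_j>c_{p-j}\text{ for all }j=0,\dots,p-1\}=1 .
$$

*The supremum is over regular models of rank $r$ with standard Gaussian errors, $X_0=0$, and all coefficients in $[-1,1]$.*

The critical value $c_k$ does not depend on $p$. Part (i) therefore disproves Johansen's conjecture for every $k$ and every $\alpha$, already for independent random walks. The sample size tends to infinity first, so this is not a small-sample distortion. The statement concerns large $p-r_0$ and is compatible with simulations in low dimensions.

The conjecture also fails in the models with a restricted constant or without deterministic terms, at least for $k\ge3$. The limit matrix formed with the regressors $(W',s,1)'$ dominates $\mathcal Q(W)$. Dropping one or two regressors subtracts a matrix of rank at most two, so the third smallest eigenvalue is still at least $\lambda_{\min}(\mathcal Q(W))$.

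Part (ii) concerns the usual remedy of testing $H(0),H(1),\dots$ in turn. That procedure can declare a system with $k$ unit roots to be trend stationary with probability close to one. The models used in the proof are close to being integrated of higher order.

Raising the critical value does not solve the problem. For large $p$, part (i) with $r_0=0$ forces any valid fixed critical value to be at least $ckp$. The limit of $LR_r$ under a given local alternative does not grow with $p$, so the local power would tend to zero.

## 3 Test and Finite-Sample Validity

Let $D_t=(\Delta X_t',\dots,\Delta X_{t-\ell+1}')'$. A *filter* is a $p\ell\times k$ matrix $b$ of rank $k$. We write $b'D$ for the sequence $b'D_1,\dots,b'D_T$.

**Assumption 1 (Null Hypothesis).** *There is a non-random filter $b_0$, whose first $p$ rows have rank $k$, such that the vectors $u_t=b_0'D_t$ are identically distributed and $u_t$ is independent of $(X_s)_{s<t}$.*

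Assumption 1 holds in model (1) whenever $H(r)$ is true and the $e_t$ are i.i.d. To see this, choose a $p\times k$ matrix $a$ of rank $k$ with $a'(\Pi,\pi)=0$, and set

$$
b_0'=a'(I,-\Gamma_1,\dots,-\Gamma_{\ell-1}).
$$

Then $u_t=a'(\mu+e_t)$. The assumption also allows nonlinear or time-varying error correction, provided that it acts within a fixed subspace of dimension $r$.

We next define a statistic for one filtered series. A *bridge* is a sequence $y=(y_0,\dots,y_N)$ with $y_0=y_N=0$. For a bridge in $\mathbb R^k$, put

$$
f_y(s)=y_{\lfloor Ns\rfloor},\qquad S(y)=\sum_{j=1}^N\Delta y_j\,y_{j-1}',\qquad \Omega(y)=\sum_{j=1}^N\Delta y_j\Delta y_j'=-S(y)-S(y)'.
$$

With $F_y(s)=\big((f_y(s)-\int f_y)',\,s-1/2\big)'$, let

$$
A(y)=\int F_yF_y',\qquad G(y)=\Big(S(y),\,-\!\int f_y\Big),\qquad Q(y)=\operatorname{Tr}\big[\Omega(y)^{-1}G(y)A(y)^{-1}G(y)'\big].
$$

This is the discrete counterpart of $\operatorname{Tr}\mathcal Q$. It depends on $y$ only through $(f_y,S(y))$, and it is invariant under nonsingular linear maps of $y$. The matrix $A(y)$ is nonsingular whenever $\Omega(y)$ is.

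A vector sequence $u_1,\dots,u_T$ with mean $\bar u$ defines, for each $N\le T$, the bridge

$$
y^N_j(u)=\sum_{t\le jT/N}(u_t-\bar u),\qquad j=0,\dots,N.
$$

Choose an integer $n$ with $k<n\le T$. In asymptotic statements, $n\to\infty$ and $n/T\to0$. Write $\Omega_N=\Omega(y^N(u))$, and define

$$
\Phi(u)=Q(y^n(u))+\operatorname{Tr}\big[(\Omega_n^{-1}\Omega_T-I)^2\big], \tag{2}
$$

with $\Phi(u)=\infty$ if $\Omega_n$ is singular. The second term is the variance ratio penalty. It is small for a random walk, and large if some combination of the cumulated series is stationary.

Let $\hat p(u)$ be the fraction of the $T!$ permutations $\sigma$ for which $\Phi(u_{\sigma(1)},\dots,u_{\sigma(T)})\ge\Phi(u)$. Optimizing over all filters gives

$$
\Phi_r=\inf_b\Phi(b'D),\qquad \hat p_r=\sup_b\hat p(b'D).
$$

Both are semialgebraic functions of the data, and hence measurable.

Finally, let $x_t=(1,t,X_{t-1}',\dots,X_{t-\ell}')'$ and

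$$
h_t=x_t'\Big(\sum_{s\le t}x_sx_s'\Big)^{\dagger}x_t,\qquad \bar h_t=\sum_{s\le t}h_s,\qquad L_T=1+\log T,\qquad \delta_T=\alpha/L_T,
$$

where $\dagger$ denotes the Moore–Penrose inverse.

**Definition 1.** *The test $\varphi_r$ rejects $H(r)$ if*

$$
\hat p_r\le\alpha-\delta_T\qquad\text{or}\qquad T\sum_{j>r}\hat\lambda_j>\frac{6kL_T\bar h_T^2}{\delta_T}. \tag{3}
$$

*The second condition is counted as false if the sample moment matrix of $(x_t',\Delta X_t')'$ is singular.*

The first condition gives the test its local power. The second is a safeguard, which we use in Section 5 for alternatives outside the I(1) model.

**Theorem 3.1 (Validity).**

*(i) Under Assumption 1, $\varphi_r$ rejects with probability at most $\alpha$, for all $T$, $p$, $\ell$, and $n$.*

*(ii) Let $c_{k,T}$ be the $1-\alpha$ quantile of $\Phi$ for i.i.d. $\mathcal N(0,I_k)$ input. If Assumption 1 holds with nondegenerate Gaussian $u_t$, then*

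$$
\mathbb P\{\Phi(b'D)>c_{k,T}\text{ for all }b\}\le\alpha .
$$

*(iii) Fix $\eta,B>0$. Consider all processes for which there are a filter $b_0$ and a vector $\nu$ such that $b_0'D_t-\nu$ is a martingale difference sequence with conditional covariance $I_k$ and $\mathbb E|b_0'D_t-\nu|^{2+\eta}\le B$. Over this class,*

$$
\limsup_{T\to\infty}\ \sup\ \mathbb P\{\Phi(b'D)>c_k\text{ for all }b\}\le\alpha .
$$

Part (iii) shows that $\Phi_r$ can be used with Johansen's tables, uniformly in the coefficients.

Part (i) also gives a confidence bound for the rank. Let $\hat r$ be the first $r$ that $\varphi_r$ does not reject, with $\hat r=p$ if all are rejected. In model (1) with i.i.d. errors, $\hat r$ exceeds the true rank with probability at most $\alpha$.

## 4 Asymptotic Distribution and Local Power

By construction, $\Phi_r\le\Phi(b_0'D)$. We now show that this inequality is asymptotically an equality. We first give a deterministic bound and then apply it.

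### 4.1 A Bound for the Profile Statistic

Let $\Sigma_D=\sum_t(D_t-\bar D)(D_t-\bar D)'$ be nonsingular, and let $w=y^n(D)$. For a bridge $z=(z_0,\dots,z_n)$ in $\mathbb R^k$ with $\Omega(z)=I$, and for $\kappa\geq0$, define

$$
\varepsilon(z)^2=\min_{C\in\mathbb R^{p\ell\times k}}\sum_{j=0}^n\big|\Sigma_D^{-1/2}w_j-Cz_j\big|^2,
\qquad
\zeta(z,\kappa)=2\varepsilon(z)\left(\frac{1+\sqrt\kappa}{\lambda_{\min}(A(z))}\right)^{1/2}.
$$

Thus $\varepsilon(z)$ measures how far the sampled data are from a rank $k$ matrix with trends $z$.

**Lemma 4.1 (Perturbation Bound).** *If $\zeta=\zeta(z,\kappa)\le1$, then every filter $b$ with $\Phi(b'D)\le\kappa$ satisfies*

$$
\sqrt{Q(z)}\le(1+\zeta)^2\sqrt{\Phi(b'D)}+4\zeta .
$$

The lemma does not require the minimizing filter to be close to $b_0$. Any filter with a bounded penalty yields nearly the same sampled path up to a linear transformation, and $Q$ is invariant to that transformation.

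### 4.2 Asymptotic Distribution

The distribution of the data may now depend on $T$.

Consider processes $J^T=(J^T_t)_{t=0}^T$ starting at zero. We say that $J^T$ *converges to $J$ with bounded characteristics* if $J^T_{\lfloor T\cdot\rfloor}\Rightarrow J$ and $J^T=M^T+R^T$, where $M^T$ is a martingale starting at zero, $R^T$ is adapted, and

$$
\sup_T\mathbb E\Big(|M^T_T|^2+\sum_t|\Delta R^T_t|\Big)<\infty .
$$

**Assumption 2 (Common Trends).**

*(i) For some non-random filter $b_0$ and vector $\nu$, the process $J^T_t=T^{-1/2}\sum_{s\le t}(b_0'D_s-\nu)$ converges with bounded characteristics to the solution of $dJ=KJ\,ds+dW_k$, $J(0)=0$. Here $K$ is a fixed matrix.*

*(ii) $\sum_{s\le t}D_s=CJ^T_t+d_0+d_1t+Y_t$, where $\max_{0\le t\le T}\mathbb E|Y_t|^2=o(T/n)$.*

*(iii) $T\|\Sigma_D^{-1}\|=O_p(1)$ and $\max_t|D_t-\bar D|=o_p(\sqrt T)$.*

*The quantities $b_0,\nu,C,d_0,d_1$ may depend on $T$.*

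In part (i), $K=0$ corresponds to the null and $K\ne0$ to a local alternative. Part (ii) requires the deviations from the common trends to be small, but not stationary. Part (iii) rules out collinearity and dominant observations.

#### Examples

In both examples, the errors are i.i.d. from a fixed distribution with mean zero and finite nonsingular covariance. Assumption 2 is verified in the appendix.

**Example 1 (I(1) model and local alternatives).** Let $X_t=a_0+a_1t+X^0_t$. The process $X^0_t$ has fixed initial values and follows (1) with $\mu=\pi=0$ and

$$
\Pi=\gamma\beta'+T^{-1}\Pi_1 .
$$

Here $\gamma$ and $\beta$ are $p\times r$, the parameter $(\gamma\beta',\Gamma_1,\dots,\Gamma_{\ell-1})$ is regular of rank $r$, and $\Pi_1$ is arbitrary. The case $\Pi_1=0$ covers every regular parameter of rank $r$.

**Example 2 (Slow error correction).** Let $\ell=1$, $X_0=\mu=\pi=0$, and $\Pi=\epsilon_T\gamma\beta'$, where the eigenvalues of $\beta'\gamma$ have negative real parts. Suppose $\epsilon_T\to0$ and $T\epsilon_T/n\to\infty$. Because $n$ may grow arbitrarily slowly, any given adjustment speed that vanishes more slowly than $1/T$ can be covered.

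**Theorem 4.2 (Asymptotic Distribution).** *Under Assumption 2,*

$$
\Phi_r=Q(y^T(b_0'D))+o_p(1)\ \Rightarrow\ \operatorname{Tr}\mathcal Q(J),
\qquad
\hat p_r=1-\Psi_k(\Phi_r)+o_p(1).
$$

*If also $K=0$ and Assumption 1 holds, the rejection probability of $\varphi_r$ tends to $\alpha$.*

The statistic therefore behaves as if the common trends were observed. The same is true of the trace statistic in Example 1, which gives the main comparison.

**Corollary 4.3 (Equivalence to the Trace Test).** *In Example 1, $\Phi_r=LR_r+o_p(1)$. The test $\varphi_r$ and the trace test take the same decision wpa1, and have the same local power function.*

### 4.3 A Closed-Form Version

Lemma 4.1 can replace the optimization over filters. Let $\hat z$ consist of the first $k$ principal components of the vectors $\Sigma_D^{-1/2}w_j$, computed without centering and transformed so that $\Omega(\hat z)=I$. Then $\hat z$ minimizes $\varepsilon$, and $\varepsilon(\hat z)^2$ is the sum of the $p\ell-k$ smallest eigenvalues of $\Sigma_D^{-1}\sum_jw_jw_j'$.

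For a critical value $\kappa$, put $\hat\zeta=\zeta(\hat z,\kappa)$. Reject if these quantities are defined and

$$
\hat\zeta\le1\qquad\text{and}\qquad\sqrt{Q(\hat z)}>(1+\hat\zeta)^2\sqrt\kappa+4\hat\zeta. \tag{4}
$$

**Corollary 4.4.** *The test (4) satisfies the size bound of Theorem 3.1(ii) if $\kappa=c_{k,T}$, and that of Theorem 3.1(iii) if $\kappa=c_k$. In Example 1, with either choice, it takes the same decision as the trace test wpa1.*

## 5 Power against Non-Local Alternatives

For model (1) with i.i.d. $\mathcal N(0,\Sigma)$ errors, let $\theta$ collect the coefficients and $\Sigma$. Let $\mathbb P_\theta$ be the law of the sample. The Bhattacharyya distance from the null is

$$
d_T(\theta)=\inf_{\theta_0\in H(r)}\Big(-\log\int\sqrt{d\mathbb P_\theta\,d\mathbb P_{\theta_0}}\Big),
$$

where the integral is over the sample space and both laws have the same initial values.

**Theorem 5.1 (Consistency).**

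*(i) Suppose the parameter is regular of rank greater than $r$, and the errors are i.i.d. with mean zero and finite nonsingular covariance. Then $\varphi_r$ rejects wpa1.*

*(ii) Consider Gaussian models $\theta_T$ whose coefficients, initial values, $\Sigma$, and $\Sigma^{-1}$ are bounded, and whose characteristic polynomials have no roots inside the unit circle. If $d_T(\theta_T)/(\log T)^4\to\infty$, then $\varphi_r$ rejects wpa1.*

*(iii) If $d_T(\theta_T)$ does not tend to infinity, no sequence of tests has size tending to zero and power at $\theta_T$ tending to one.*

Part (ii) allows higher-order integration, seasonal unit roots, and roots that approach the unit circle at different rates. We do not know whether its logarithmic factor can be removed.

## 6 Conclusions

The trace test does not control size over the hypothesis that the cointegration rank is at most $r$, even at fixed I(1) parameters. Its local power can nevertheless be attained by a test that is valid in finite samples, for all coefficients and all i.i.d. errors. Validity holds for every $n$, and the power results hold for all $n\to\infty$ with $n=o(T)$. We have not studied power in small samples, where the choice of $n$ will matter.

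## Appendix

Constants $c$ and $C$ may change from line to line.

## A Proof of the Size Results (Theorem 2.1)

**Part (i).** By increasing $C$, we may assume $m\ge15$. Write $W=W_m$. We detrend by the endpoints, as do Bykhovskaya and Gorin (2022), and set

$$
B(s)=W(s)-\int W-(s-\tfrac12)W(1),\qquad S=\int dW\,B',\qquad A=\int BB' .
$$

The components of $B$ are linear combinations of those of $F$, so $\mathcal Q(W)\succeq SA^{-1}S'$. The last matrix has the same eigenvalues as $A^{-1/2}S'SA^{-1/2}$. It therefore suffices to show, with the stated probability, that

$$
\sqrt m\,\|v'B\|_{L^2}\le C|Sv|\qquad\text{for all }v\in\mathbb R^m. \tag{5}
$$

Itô's formula and the identity $\int(s-\frac12)\,dW=\frac12W(1)-\int W$ give $S+S'=-I$. Hence $v'Sv=-|v|^2/2$, and

$$
|v|\le2|Sv|. \tag{6}
$$

Divide $[0,1]$ into $N=\lfloor m/4\rfloor\ge m/5$ equal intervals. Let $P$ replace a function by its average on each interval. Let $g$ be the difference between the function $s\mapsto s$ and its image under $P$, so that $\|g\|_{L^2}=1/(\sqrt{12}N)$. Then

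$$
B-PB=(W-PW)-gW(1).
$$

By Brownian scaling,

$$
\int dW\,(W-PW)'=\frac1N\sum_{i=1}^NS_i,\qquad \int(W-PW)(W-PW)'=\frac1{N^2}\sum_{i=1}^NA_i .
$$

Here the pairs $(S_i,A_i)$ are i.i.d. copies of $(\int dW\,\bar W',\int\bar W\bar W')$, with $\bar W=W-\int W$.

For unit vectors $v_1,v_2$, the variables $v_1'S_iv_2$ and $v_1'A_iv_2$ lie in the sum of the Wiener chaoses of order at most two. Their second moments are bounded by an absolute constant. Each such variable $\xi$ therefore satisfies $\mathbb E\exp(|\xi|/C)\le2$ (Janson, 1997, Theorem 6.7). By Markov's inequality, an average of $N$ independent copies exceeds $x$ in absolute value with probability at most $2^Ne^{-Nx/C}$.

The spectral norm is at most twice the maximum of the bilinear form over a $1/4$-net of the sphere, and there is such a net with at most $9^m$ points. Taking $x$ to be a large absolute constant gives

$$
\Big\|\frac1N\sum_iS_i\Big\|+\Big\|\frac1N\sum_iA_i\Big\|\le C
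$$

with probability at least $1-2e^{-m}$. With probability at least $1-2e^{-m/2}$, we also have $|W(1)|\le2\sqrt m$ and $|\int g\,dW|\le2\sqrt m\|g\|_{L^2}$. On these events, $S_0=\int dW\,(PB)'$ satisfies

$$
\|S-S_0\|\le C,\qquad \sqrt m\,\|v'(B-PB)\|_{L^2}\le C|v|\quad\text{for all }v. \tag{7}
$$

The $N$ increments of $W$ over the intervals, multiplied by $\sqrt N$, form an $m\times N$ standard Gaussian matrix. Its smallest singular value is at least $\sqrt m-\sqrt N-x$ with probability at least $1-e^{-x^2/2}$ (Davidson and Szarek, 2001, Theorem II.13). Taking $x=\sqrt m/4$ yields

$$
|S_0v|\ge\tfrac14\sqrt m\,\|v'PB\|_{L^2}\qquad\text{for all }v.
$$

With (7), this gives $\sqrt m\|v'B\|_{L^2}\le4|Sv|+C|v|$. Now (6) implies (5).

The statement about $LR_r$ follows because its weak limit is the sum of the $k$ smallest eigenvalues of $\mathcal Q(W_{p-r_0})$.

**Part (ii).** Consider the model

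$$
\Delta X_{1t}=t-\epsilon X_{1,t-1}+e_{1t},\qquad 
\Delta X_{jt}=X_{j-1,t-1}-\epsilon X_{j,t-1}+e_{jt}\quad(2\le j\le r),
$$

with $\Delta X_{jt}=e_{jt}$ for $j>r$. For $0<\epsilon<1$, it is regular of rank $r$. For fixed $T$, its law is continuous in $\epsilon$ in total variation. The supremum in the theorem is therefore at least the probability at $\epsilon=0$, which we now study.

Stack the observations in rows. Split $e=(e_1,e_2)$ and $a=(a_1',a_2')'$ into the first $r$ and last $k$ coordinates. Let $E$ have rows $(t,X_{1,t-1},\dots,X_{r-1,t-1})$, so that

$$
\Delta X\,a=Ea_1+ea .
$$

Column $j$ of $E$, divided by $T^j$, converges uniformly in probability to $s^j/j!$. Hence $|M_1Ea_1|\ge cT^{3/2}|a_1|$ for all $a_1$, wpa1, where $c$ depends on $r$. Also $\|e\|^2=T(1+o_p(1))$.

The numbers $\hat\lambda_j/(1-\hat\lambda_j)$ are the generalized eigenvalues associated with the quotient

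$$
\frac{|(P_x-P_1)\Delta Xa|^2}{|M_xea|^2}.
$$

Take $|a|=1$. The denominator is at most $\|e\|^2$. If $|a_1|\ge T^{-3/4}$, the numerator is at least $cT^{3/2}$ wpa1. In particular, $\hat\lambda_r\to_p1$, and $LR_j\to_p\infty$ for all $j<r$.

Let $V$ be the residuals from regressing the $k$ lagged random walks on a constant and $E$. If $|a_1|<T^{-3/4}$, then

$$
|(P_x-P_1)\Delta Xa|\ge|P_Vea|\ge|P_Ve_2a_2|-T^{-3/4}\|e\| .
$$

The invariance principle gives $e_2'P_Ve_2\Rightarrow S_rA_r^{-1}S_r'$, where

$$
S_r=\int dW_k\,(W_k-P_rW_k)',\qquad A_r=\int(W_k-P_rW_k)(W_k-P_rW_k)',
$$

and $P_r$ projects on the polynomials of degree at most $r$. Combining the two cases,

$$
T\hat\lambda_p\ge\lambda_{\min}(e_2'P_Ve_2)-o_p(1).
$$

Now let $r\to\infty$. Then $A_r\to0$ almost surely. Let $\mathcal V\phi(s)=\int_0^s\phi$, and let $\phi_0,\dots,\phi_r$ be the orthonormal polynomials. We have

$$
\mathbb ES_r=-\sum_{i=0}^r\langle\phi_i,\mathcal V\phi_i\rangle\, I=-\frac12\sum_{i=0}^r\Big(\int\phi_i\Big)^2I=-\frac12I .
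$$

Each entry of $S_r+I/2$ is a double Wiener integral whose kernel is that of $(I-P_r)\mathcal V$. Its variance is at most twice the squared Hilbert–Schmidt norm of this operator, which tends to zero. Hence $\lambda_{\min}(S_rA_r^{-1}S_r')\to_p\infty$.

For $r\le j<p$, we have $LR_j\ge T\hat\lambda_p$ and $c_{p-j}\le\max_{i\le k}c_i$. This proves the claim. ∎

## B Proof of Validity (Theorem 3.1)

We need two lemmas. The first adapts the least squares recursion of Lai and Wei (1982) to sampling without replacement.

**Lemma B.1.** *Under Assumption 1, the second condition in (3) has probability at most $\delta_T$.*

*Proof.* Stack the $u_t'$ in a matrix $u$. Let $z=\sqrt T\,M_1u(u'M_1u)^{-1/2}$, and let $z=0$ if the inverse does not exist.

Let $a$ be the first $p$ rows of $b_0$. Then $M_Z\Delta Xa=M_Zu$. When the moment matrix in Definition 1 is nonsingular, Ky Fan's minimum principle and $M_1\succeq M_Z$ give

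$$
\sum_{j>r}\hat\lambda_j\le k-\operatorname{Tr}\big[(u'M_Zu)^{-1}u'M_xu\big]\le k-\operatorname{Tr}\big[(u'M_1u)^{-1}u'M_xu\big]=\frac{\|P_xz\|_F^2}T .
$$

By Markov's inequality, it suffices to prove

$$
\mathbb E\big(\|P_xz\|_F^2/\bar h_T^2\big)\le6kL_T. \tag{8}
$$

Let $\mathcal G_t$ be generated by $X_1,\dots,X_t$ and the unordered sample $\{u_1,\dots,u_T\}$. The vectors $u_t,\dots,u_T$ are i.i.d. and jointly independent of $(X_s)_{s<t}$. Given $\mathcal G_{t-1}$, the rows $z_t,\dots,z_T$ are thus a uniformly random ordering of the values not yet drawn. Define

$$
m_t=\mathbb E(z_t\mid\mathcal G_{t-1}),\qquad v_t=\mathbb E(|z_t|^2\mid\mathcal G_{t-1}),\qquad \xi_t=z_t-m_t .
$$

The vector $m_t$ is the mean of $T-t+1$ draws without replacement from a population with mean zero and mean square at most $k$. Therefore

$$
\sum_t\mathbb E|m_t|^2\le\sum_t\frac k{T-t+1}\le kL_T .
$$

The sequence $v_t=\mathbb E(|z_T|^2\mid\mathcal G_{t-1})$ is a martingale with mean at most $k$ and values in $[0,T]$. Doob's inequality gives $\mathbb P(\max_tv_t>x)\le k/x$. Integrating, we obtain $\mathbb E\max_tv_t\le kL_T$.

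Let $N_t$ be the explained sum of squares in the regression of $\xi_1,\dots,\xi_t$ on $x_1,\dots,x_t$. Let $\hat\xi_t$ be the forecast of $\xi_t$ from the first $t-1$ observations. The updating formula for the residual sum of squares gives

$$
N_t=N_{t-1}+|\xi_t|^2-(1-h_t)|\xi_t-\hat\xi_t|^2 .
$$

This also holds if $x_t$ is outside the span of its predecessors, because then $h_t=1$ and the residual sum of squares is unchanged.

Both $h_t$ and $\hat\xi_t$ are $\mathcal G_{t-1}$-measurable, so $\mathbb E(N_t\mid\mathcal G_{t-1})\le N_{t-1}+h_tv_t$. The sequence $\bar h_t$ is predictable and nondecreasing, with $\bar h_1=1$. Dividing by $\bar h_t^2$ and summing gives

$$
\mathbb E\frac{N_T}{\bar h_T^2}\le\mathbb E\Big(\max_tv_t\sum_t\frac{h_t}{\bar h_t^2}\Big)\le2kL_T,
$$

where we used $\sum_th_t/\bar h_t^2\le1+\int_1^\infty x^{-2}dx=2$. Finally, $\|P_xz\|_F^2\le2N_T+2\sum_t|m_t|^2$, which proves (8). ∎

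**Lemma B.2.** *Let $J^T$ converge with bounded characteristics to $J$, where $J$ is as in Assumption 2(i) or is a standard Brownian bridge. Put $u_t=\Delta J^T_t$. Then the pairs $(f_y,S(y))$ for $y=y^n(u)$ and $y=y^T(u)$ differ by $o_p(1)$, using the supremum norm for $f_y$. They converge weakly to a limit at which $\Omega=I$ and $A$ is almost surely nonsingular. Moreover,*

$$
\Phi(u)=Q(y^n(u))+o_p(1)=Q(y^T(u))+o_p(1)\Rightarrow\operatorname{Tr}\mathcal Q(J).
$$

*Proof.* By Kurtz and Protter (1991, Theorem 2.2), convergence with bounded characteristics implies

$$
\Big(J^T_{\lfloor T\cdot\rfloor},\ \sum_t\Delta J^T_t(J^T_{t-1})'\Big)\Rightarrow\Big(J,\ \int dJ\,J'\Big).
$$

Let $\tau(t)$ be the last grid point $\lfloor jT/n\rfloor$ not exceeding $t$, and put $g_t=J^T_{t-1}-J^T_{\tau(t-1)}$. The sequence $g_t$ is predictable, and $\max_t|g_t|=o_p(1)$ because $J$ is continuous.

The sum in the display differs from the corresponding sum on the grid by $\sum_t\Delta J^T_tg_t'$. The contribution of $R^T$ to this difference is $o_p(1)$. For every $\epsilon>0$, the contribution of $M^T$ equals $\sum_t\Delta M^T_tg_t'1\{|g_t|\le\epsilon\}$ wpa1, and this sum has second moment at most $C\epsilon^2$. The difference is therefore $o_p(1)$.

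The bridges are obtained by subtracting $(t/T)J^T_T$ from $J^T_t$. By summation by parts, this changes both sums by the same continuous function of the path, up to $o_p(1)$. So the two pairs differ by $o_p(1)$ and converge to $(B,\int dB\,B')$, where $B(s)=J(s)-sJ(1)$.

Itô's formula and $\Omega=-S-S'$ give $\Omega\to_pI$ in both cases. The penalty in (2) is thus $o_p(1)$. The limit of $A$ is nonsingular, because no nonzero linear combination of the components of $B$ is an affine function. Subtracting a linear trend leaves $\mathcal Q$ unchanged, so the continuous mapping theorem completes the proof. ∎

*Proof of Theorem 3.1.* (i) The sequence $u=b_0'D$ is i.i.d., so its permutation $p$-value satisfies $\mathbb P\{\hat p(u)\le x\}\le x$. Because $\hat p_r\ge\hat p(u)$, the first condition in (3) has probability at most $\alpha-\delta_T$. Lemma B.1 bounds the second.

(ii) The event implies $\Phi(b_0'D)>c_{k,T}$, and $\Phi$ is invariant under nonsingular affine maps of its input.

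(iii) Take any sequence of processes from the class. By the martingale invariance principle, $T^{-1/2}\sum_{s\le t}(b_0'D_s-\nu)$ converges to $W_k$, with bounded characteristics. Lemma B.2 gives $\Phi(b_0'D)\Rightarrow\operatorname{Tr}\mathcal Q(W_k)$.

It remains to check that $\Psi_k$ is continuous. For fixed $x$, the variable $\det(\int FF')\,[\operatorname{Tr}\mathcal Q(W_k)-x]$ lies in a finite sum of Wiener chaoses. Such a variable is constant or has a density (Shigekawa, 1980). It is not identically zero, because

$$
\operatorname{Tr}\mathcal Q(W_k)\ge12\Big|\int(s-\tfrac12)\,dW_k\Big|^2\sim\chi^2_k .
$$

So $\Psi_k$ has no atom at $x$. ∎

## C Proofs for Section 4

*Proof of Lemma 4.1.* For a bridge $\rho$, write $\|\rho\|_2^2=\sum_j|\rho_j|^2$, and note that $\|\Delta\rho\|_2\le2\|\rho\|_2$. Put

$$
\eta=2\varepsilon(z)(1+\sqrt\kappa)^{1/2},\qquad \lambda=\lambda_{\min}(A(z)).
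$$

Then $\zeta=\eta/\sqrt\lambda$. The last diagonal entry of $A(z)$ is $1/12$, so $\lambda\le1/12$ and $2\eta\le\zeta\le1$.

*Step 1.* By invariance, normalize $b$ so that $\Omega(b'w)=I$. The penalty in (2) is at most $\kappa$, so $\|b'\Sigma_Db\|\le1+\sqrt\kappa$. Multiplying the fit that defines $\varepsilon(z)$ by $b'\Sigma_D^{1/2}$ gives

$$
b'w=Lz+\tilde\rho,\qquad\|\tilde\rho\|_2\le\eta/2,
$$

for some $k\times k$ matrix $L$. For a unit vector $v$,

$$
1=\|v'b'\Delta w\|_2\le|L'v|+\eta .
$$

Hence $L$ is invertible and $\|L^{-1}\|\le2$. Using only $\eta\le1/2$, we have shown that

$$
y:=L^{-1}b'w=z+\rho,\qquad\|\rho\|_2\le\eta. \tag{9}
$$

*Step 2.* Summation by parts gives

$$
S(y)-S(z)=\sum_j\Delta z_j\rho_{j-1}'-\sum_j\rho_j\Delta z_j'+\sum_j\Delta\rho_j\rho_{j-1}' .
$$

Because $\Omega(z)=I$, it follows that

$$
\|S(y)-S(z)\|_F\le2\eta+2\eta^2\le3\eta,\qquad\sup_s|f_y(s)-f_z(s)|\le\eta. \tag{10}
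$$

In particular, $\|G(y)-G(z)\|_F\le4\eta$. Also $\|\Omega(y)\|^{1/2}\le1+2\eta\le1+\zeta$. For every $v$,

$$
\|v'F_y\|_{L^2}\le\|v'F_z\|_{L^2}+\eta|v|\le(1+\zeta)\|v'F_z\|_{L^2},
$$

so $(1+\zeta)^2A(z)\succeq A(y)$. Combining these bounds,

$$
\sqrt{Q(y)}\ge\frac{\|G(y)A(z)^{-1/2}\|_F}{(1+\zeta)^2}\ge\frac{\sqrt{Q(z)}-4\zeta}{(1+\zeta)^2}.
$$

The lemma follows because $Q(y)=Q(b'w)\le\Phi(b'D)$. ∎

**Lemma C.1.** *Under Assumption 2(iii),*

$$
\sup_b\big|\hat p(b'D)-1+\Psi_k(\Phi(b'D))\big|=o_p(1).
$$

*Proof.* First consider non-random arrays $z_1,\dots,z_T\in\mathbb R^k$ with

$$
\sum_tz_t=0,\qquad\sum_tz_tz_t'=I,\qquad\max_t|z_t|\to0 .
$$

Let $J^T_t=\sum_{s\le t}z_{\sigma(s)}$, where $\sigma$ is a uniform permutation.

For bounded vectors $a_t$, the sum $\sum_ta_t'z_{\sigma(t)}$ has mean zero and variance $(T-1)^{-1}\sum_t|a_t-\bar a|^2$. Its possible summands tend to zero uniformly. If the variance converges, the sum is asymptotically normal by Hoeffding (1951, Theorem 3). So the finite-dimensional distributions of $J^T$ converge to those of a standard Brownian bridge. Each coordinate is tight by the invariance principle for sampling without replacement (Billingsley, 1968, Theorem 24.1).

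The martingale part of $J^T$ has second moment at most $k$. As in Lemma B.1, the conditional mean $m_t$ of $z_{\sigma(t)}$ satisfies $\mathbb E|m_t|^2\le k/[T(T-t+1)]$. Thus $\sum_t\mathbb E|m_t|\le2\sqrt k$, and Lemma B.2 applies. Because $\Psi_k$ is continuous, the permutation distribution function of $\Phi$ converges to $\Psi_k$ uniformly.

This holds along every such sequence of arrays. The convergence is therefore uniform over all arrays with $\max_t|z_t|\le\epsilon_T$, for any $\epsilon_T\to0$.

For a filter $b$, take $z_t=(b'\Sigma_Db)^{-1/2}b'(D_t-\bar D)$. This standardization does not change $\Phi$ or $\hat p$. Uniformly in $b$,

$$
\max_t|z_t|^2\le\|\Sigma_D^{-1}\|\max_t|D_t-\bar D|^2=o_p(1),
$$

which proves the lemma. ∎

*Proof of Theorem 4.2.* Let $z^0=\Omega(b_0'w)^{-1/2}b_0'w$. By Lemma B.2, this is defined wpa1, $1/\lambda_{\min}(A(z^0))=O_p(1)$, and

$$
\Phi(b_0'D)=Q(z^0)+o_p(1)=Q(y^T(b_0'D))+o_p(1)\Rightarrow\operatorname{Tr}\mathcal Q(J).
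$$

Assumption 2(ii) gives

$$
w=C\,y^n(\Delta J^T)+y^n(\Delta Y),\qquad\mathbb E\|y^n(\Delta Y)\|_2^2\le4n\max_t\mathbb E|Y_t|^2=o(T). \tag{11}
$$

The first term is a linear transformation of $z^0$. Hence

$$
\varepsilon(z^0)^2\le\|\Sigma_D^{-1}\|\,\|y^n(\Delta Y)\|_2^2=o_p(1),
$$

and $\zeta(z^0,\kappa)=o_p(1)$ for each fixed $\kappa$.

On the event $\Phi(b_0'D)\le\kappa$, the infimum defining $\Phi_r$ can be restricted to filters with $\Phi(b'D)\le\kappa$. On this event, Lemma 4.1 gives

$$
Q(z^0)-o_p(1)\le\Phi_r\le\Phi(b_0'D).
$$

Letting $\kappa\to\infty$ proves the first claim. The second follows from Lemma C.1, because $\Psi_k$ is continuous and nondecreasing.

If $K=0$, then $\hat p_r$ is asymptotically uniform. Lemma B.1 and $\delta_T\to0$ give the last claim. ∎

*Verification of Example 1.* All statistics are invariant to $a_0$ and $a_1$, so set them to zero. Let $\gamma_\perp$ and $\beta_\perp$ be orthogonal complements, with $\operatorname{Var}(\gamma_\perp'e_t)=I$. Put

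$$
\Gamma=I-\sum_j\Gamma_j,\qquad\Xi=\beta_\perp(\gamma_\perp'\Gamma\beta_\perp)^{-1},\qquad\tilde e_t=e_t+T^{-1}\Pi_1X_{t-1}.
$$

The Granger representation (Johansen, 1995, Theorem 4.2) is an algebraic identity in the input sequence. Applied to $\tilde e_t$, it gives

$$
X_t=\Xi\gamma_\perp'\sum_{s\le t}\tilde e_s+\sum_{i=0}^{t-1}\Xi_i\tilde e_{t-i}+q_t .
$$

Here $q_t$ is non-random and bounded, and $\Xi_t$, $\Delta q_t$, and $\beta'q_t$ decay geometrically. Gronwall's inequality yields $\max_t\mathbb E|X_t|^2=O(T)$.

Take $b_0'=\gamma_\perp'(I,-\Gamma_1,\dots,-\Gamma_{\ell-1})$, so that $b_0'D_t=\gamma_\perp'\tilde e_t$. Then $X_t-\sqrt T\,\Xi J^T_t$ and $\Delta X_t$ have uniformly bounded second moments. This proves Assumption 2(ii). Uniformly in $t$,

$$
J^T_t=T^{-1/2}\sum_{s\le t}\gamma_\perp'e_s+T^{-1}\sum_{s\le t}KJ^T_{s-1}+o_p(1),\qquad K=\gamma_\perp'\Pi_1\Xi .
$$

The drift of $J^T$ has expected total variation at most $CT^{-3/2}\sum_t\mathbb E|X_{t-1}|=O(1)$. Donsker's theorem now gives Assumption 2(i).

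The vector $(D_t',X_{t-1}'\beta)'$ differs from a stationary mean-zero linear process by terms whose expected squared norms sum to $O(1)$. That process has nonsingular covariance. Indeed, it is a nonsingular transformation of the stationary version of $(\Delta X_t,\dots,\Delta X_{t-\ell+1},\beta'X_{t-\ell})$, in which each block has its own nondegenerate innovation. The ergodic theorem and the finite variance give Assumption 2(iii). ∎

*Verification of Example 2.* Take $b_0=\gamma_\perp$, normalized as above. Then $\gamma_\perp'X_t$ is a random walk, which gives Assumption 2(i) with $K=0$.

For large $T$, we have $\|(I+\epsilon_T\beta'\gamma)^i\|\le Ce^{-c\epsilon_Ti}$. Hence $\mathbb E|\beta'X_t|^2=O(1/\epsilon_T)=o(T/n)$. The matrix $(\gamma_\perp,\beta)$ is nonsingular, so part (ii) follows. Part (iii) follows from $\sum_t\mathbb E|\Delta X_t-e_t|^2=O(T\epsilon_T)=o(T)$. ∎

*Proof of Corollary 4.3.* Use the notation of Example 1, stack observations in rows, and let $u=\tilde e\gamma_\perp$. Let $Z_+$ have rows $(Z_t',X_{t-1}'\beta)$, and let $F$ be the demeaned matrix with rows $((J^T_{t-1})',t/T)$. Because $(\beta,\Gamma'\gamma_\perp)$ is nonsingular, the columns of $(Z_+,F)$ span the same space as the regressors $x$.

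The verification of Example 1 shows that $T^{-1}(Z_+,\Delta X)'(Z_+,\Delta X)$ and $T^{-1}F'F$ have nonsingular limits. It also gives

$$
Z_+'\tilde e=O_p(\sqrt T),\qquad F'\tilde e=O_p(\sqrt T),\qquad Z_+'F=o_p(T). \tag{12}
$$

The first two bounds follow from martingale second moments and $\mathbb E|\tilde e_t-e_t|^2=O(1/T)$. For the third, approximate the columns of $F$ uniformly by step functions and apply the ergodic theorem.

Choose an orthonormal basis $U=(U_1,U_2)$ for the span of $M_Z\Delta X$, with $U_2$ spanning $M_Zu$. Let $V_1$ and $V_2$ be orthonormal bases for the spans of $M_ZZ_+$ and $M_{Z_+}F$, and put $V=(V_1,V_2)$. The $\hat\lambda_j$ are the squared singular values of $U'V$.

By (12) and $V_2'\Delta X=V_2'\tilde e$, all blocks of $U'V$ except $U_1'V_1$ are $O_p(T^{-1/2})$. The singular values of $U_1'V_1$ converge to the $r$ canonical correlations between $\Delta X_t$ and $\beta'X_{t-1}$ given $Z_t$. These are positive, because $\gamma$ has rank $r$.

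Thus $U'V$ is a rank $r$ matrix plus a perturbation of small spectral norm. We use the second-order expansion of its trailing squared singular values, as in Moon and Weidner (2017), which here has a short direct proof. Block elimination multiplies $U'V$ on both sides by matrices $I+O_p(T^{-1/2})$. The result is block diagonal, with blocks $U_1'V_1$ and $U_2'V_2+O_p(T^{-1})$. Each singular value changes by a factor $1+O_p(T^{-1/2})$, so

$$
\sum_{j>r}\hat\lambda_j=\|U_2'V_2\|_F^2+O_p(T^{-3/2}).
$$

Using (12) once more,

$$
LR_r=T\operatorname{Tr}\big[(u'M_1u)^{-1}u'P_Fu\big]+o_p(1)=Q(y^T(u))+o_p(1).
$$

Theorem 4.2 now gives $\Phi_r=LR_r+o_p(1)$ and $\hat p_r=1-\Psi_k(LR_r)+o_p(1)$. The second condition in (3) fails wpa1, because its threshold diverges.

By Girsanov's theorem, the law of $J$ is absolutely continuous with respect to that of $W_k$. So $\Psi_k(\operatorname{Tr}\mathcal Q(J))$ has no atom at $1-\alpha$, and the two decisions agree wpa1. ∎

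*Proof of Corollary 4.4.* By Lemma 4.1, condition (4) implies $\Phi(b'D)>\kappa$ for every filter. This gives the size bounds.

In Example 1, $\varepsilon(\hat z)\le\varepsilon(z^0)=o_p(1)$ and $\Phi(b_0'D)=O_p(1)$. Apply (9) with $z=\hat z$ and $b=b_0$. It gives $L^{-1}z^0=\hat z+\rho$, with $\|\rho\|_2=o_p(1)$.

Both $z^0$ and $\hat z$ have $\Omega=I$, so $L'L=I+o_p(1)$. Therefore $\|L\hat z-z^0\|_2=o_p(1)$. By (10) and Lemma B.2,

$$
Q(\hat z)=Q(z^0)+o_p(1)=LR_r+o_p(1),\qquad1/\lambda_{\min}(A(\hat z))=O_p(1).
$$

Lemma B.2 also gives $\Psi_k(c_{k,T})\to1-\alpha$, so $c_{k,T}$ is bounded and $\hat\zeta=o_p(1)$. The last paragraph of the previous proof now applies. ∎

## D Proof of Consistency (Theorem 5.1)

**Part (i).** Apply the verification of Example 1 at the true rank $r_0>r$. It gives Assumption 2(iii) and the decomposition (11), where $C$ now has $p-r_0<k$ columns.

For each filter $b$, there is thus a vector $v\ne0$ with $v'b'C=0$. For the sequence $b'D$, this vector satisfies

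$$
v'\Omega_nv\le4|bv|^2\|y^n(\Delta Y)\|_2^2\le4\|\Sigma_D^{-1}\|\,\|y^n(\Delta Y)\|_2^2\;v'\Omega_Tv .
$$

The factor multiplying $v'\Omega_Tv$ is $o_p(1)$ and does not depend on $b$. So $\Phi(b'D)$ diverges uniformly in $b$, and Lemma C.1 gives $\hat p_r\to_p0$.

**Part (ii).** We show that the second condition in (3) holds wpa1.

*Step 1: the threshold.* The companion matrices are bounded and have spectral radius at most one. By the Schur decomposition, their powers grow at most polynomially, uniformly along the sequence. Hence $\max_t|X_t|\le T^C$ wpa1.

Let $\omega_t=(x_t',\Delta X_t')'$. For a sufficiently large fixed $t_0$, and for all initial values, $\det\sum_{t\le t_0}\omega_t\omega_t'$ is a nonzero polynomial in $X_1,\dots,X_{t_0}$. To see this, take a path that is zero for $\ell+2$ periods and then runs through the $p$ unit vectors, each followed by $\ell$ zeros. The resulting $\omega_t$ span the whole space.

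Along any subsequence on which the parameters and initial values converge, $\sum_{t\le t_0}\omega_t\omega_t'$ therefore converges in law to an almost surely nonsingular matrix. It follows that

$$
\sum_{t\le t_0}\omega_t\omega_t'\succeq T^{-1}I\qquad\text{wpa1}. \tag{13}
$$

Put $V_t=\sum_{s\le t}x_sx_s'$. For $t>t_0$,

$$
h_t=1-\frac{\det V_{t-1}}{\det V_t}\le\log\frac{\det V_t}{\det V_{t-1}} .
$$

So, wpa1, $\bar h_T\le C\log T$ and the threshold in (3) is at most $C(\log T)^4$.

*Step 2: the restricted estimator.* Write the model as $\Delta X_t=\Theta x_t+e_t$. Let $\tilde\theta=(\tilde\Theta,\tilde\Sigma)$ maximize the Gaussian likelihood $\mathcal L$ under $H(r)$. By (13), wpa1,

$$
\tilde\Sigma\succeq T^{-2}(I+\tilde\Theta\tilde\Theta').
$$

Because $\Theta=0$ satisfies $H(r)$, also

$$
\det\tilde\Sigma\le\det\Big(T^{-1}\sum_t\Delta X_t\Delta X_t'\Big)\le T^C\qquad\text{wpa1}.
$$

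For a suitable constant $C_1$, it follows that $\tilde\theta$ lies wpa1 in the convex set

$$
\mathcal K=\{(\Theta,\Sigma):\ \|\Theta\|\le T^{C_1},\ \ T^{C_1}I\succeq\Sigma\succeq T^{-C_1}I\}.
$$

On $\mathcal K$, the function $\log\mathcal L$ has Lipschitz constant at most $T^{C_2}$, wpa1.

*Step 3: the likelihood ratio.* We use the covering argument of Le Cam (1973). The set $\mathcal K\cap H(r)$ contains a non-random $T^{-C_2}$-net with at most $T^{C_3}$ points. Write $d=d_T(\theta_T)$. For each net point $\theta_0$,

$$
\mathbb P_{\theta_T}\big\{\mathcal L(\theta_0)\ge e^{-d}\mathcal L(\theta_T)\big\}\le e^{d/2}\int\sqrt{d\mathbb P_{\theta_T}\,d\mathbb P_{\theta_0}}\le e^{-d/2}.
$$

Because $T^{C_3}e^{-d/2}\to0$, a union bound gives

$$
LR_r\ge2\log\frac{\mathcal L(\theta_T)}{\mathcal L(\tilde\theta)}\ge2(d-1)\qquad\text{wpa1}.
$$

Finally,

$$
T\sum_{j>r}\hat\lambda_j\ge T\big(1-e^{-LR_r/T}\big)\ge\tfrac12\min(T,LR_r),
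$$

which exceeds $C(\log T)^4$ wpa1.

**Part (iii).** Let $\varphi$ be any test, with values in $[0,1]$. Split the affinity integral according to $\varphi$ and $1-\varphi$. The Cauchy–Schwarz inequality gives

$$
\int\sqrt{d\mathbb P_{\theta_T}\,d\mathbb P_{\theta_0}}\le\sqrt{\mathbb E_{\theta_0}\varphi}+\sqrt{1-\mathbb E_{\theta_T}\varphi}.
$$

The supremum of the left side over $\theta_0\in H(r)$ is $e^{-d_T(\theta_T)}$. If the size tends to zero and the power tends to one, then $d_T(\theta_T)\to\infty$. ∎
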